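\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}[theorem]{Condition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}

\title{Nearly Cubic Lower Bounds for Hilbert Numbers\\ from Approximate Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hilbert number $H(n)$ is the supremum of the number of limit cycles of planar polynomial vector fields of degree at most $n$. The lower bounds known to us exceed $n^2$ only by logarithmic factors, whereas Lloyd conjectured cubic growth. We prove that $H(n)\geq n^{3-o(1)}$. The limit cycles that we construct all surround a single singular point. The proof rests on sums of variables in which the fast terms cancel and a slower term becomes visible, which can be viewed as approximate conservation laws. We construct networks with $\ell$ species and many timescales that have $\ell^{2-o(1)}$ such laws, organized in partitions of the species. We then show that each of these laws can be made to produce a number of limit cycles proportional to the degree. The same bound follows for stable limit cycles of mass action networks with two species. As a case study, we treat a binary network that gives an explicit superquadratic estimate.
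\end{abstract}

\section{Introduction}

{\em Limit cycles} describe self-sustained oscillations in mechanics, chemistry and biology. The second part of Hilbert's 16th problem asks how many of them a planar polynomial vector field of degree $n$ can have \cite{Ily}. The supremum of these numbers is the {\em Hilbert number} $H(n)$. Smale's 13th problem asks whether $H(n)$ is bounded by a power of $n$ \cite{Smale}, and Lloyd conjectured that it is of order $n^3$ \cite{Lloyd}.

The known constructions fall well short of this order. Quadratic lower bounds go back to Otrokov \cite{Otr}. In 1995, Christopher and Lloyd obtained a bound of order $n^2\log n$ \cite{CL}. Han and Li improved the constant, showing that $\liminf H(n)/(n^2\log n)\geq 1/(2\log 2)$ \cite{HL}. The order $n^2\log n$ was also reached with canard cycles \cite{ACDP}. We recall a 2026 announcement of a bound of order $n^2(\log n)^2$, obtained by perturbing Chebyshev Hamiltonians, but we have not been able to check that reference. None of these results raises the exponent above $2$.

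The difficulty is that a vector field of degree $n$ has only about $n^2$ coefficients, and a bifurcation argument normally spends one coefficient on each cycle. To do better, the same coefficients must serve many cycles. Christopher and Lloyd achieve this by repeatedly pulling the field back under a folding map. Each folding doubles the degree, which is why the gain is logarithmic.

We use a different mechanism, which has a counterpart in the theory of model reduction. Desoeuvres, Iosif, L\"uders, Radulescu, Rahkooy, Sei\ss{} and Sturm \cite{DIL} study {\em approximate conservation laws} of chemical reaction networks, which are first integrals of the dominant part of the dynamics. They show that such a law is slower than the species that compose it. In the linear case, the fast reactions cancel in the sum over a {\em pool} of species, and the pool moves on a timescale that none of its members displays. They use this to uncover the hidden timescales of a given model. We adopt their terminology and use a similar cancellation, on a hierarchy of scales like theirs, to store many slow terms in a few polynomials and recover each of them many times.

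In the present work we prove that there is an absolute constant $C$ such that, for all large $n$,
\begin{equation}\label{eq:main}
H(n)\;\geq\; n^3\exp\!\big(-C(\log n\,\log\log n)^{2/3}\big).
\end{equation}
Thus $H(n)$ is not of order $n^{2+o(1)}$, the exponent in Smale's problem cannot be smaller than $3$, and the lower bound in Lloyd's conjecture holds up to a factor $n^{o(1)}$. We prove no upper bound.

Several ingredients have precedents. Scalar non-autonomous equations are a classical source of limit cycles \cite{LN}, and the freedom of their return maps was studied in \cite{Panov}. Recovering one quantity from many disjoint small sets of coordinates is the defining property of {\em locally decodable codes} \cite{KT}. Our use of characters and cosets follows matching vector codes \cite{Yek,DGY}, and our use of the Euclidean norm follows Behrend \cite{Beh} and \cite{DGY}. We combine this with binary expansions and subgroups of higher rank. All the statements that we need are proved below.

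The paper is organized as follows. Section~\ref{sec:models} turns compositions of one-dimensional flows into planar polynomial vector fields. Section~\ref{sec:acl} defines pools and constructs networks that have many of them. Section~\ref{sec:cycles} converts pools into limit cycles and proves \eqref{eq:main}. After the conclusions, Section~\ref{sec:case} works out a simple family of networks.

\section{Models}\label{sec:models}

We consider systems
\[
\dot x_1=F_1(x_1,x_2),\qquad \dot x_2=F_2(x_1,x_2),
\]
where $F_1,F_2$ are real polynomials. The degree of the system is the larger of their degrees, and a limit cycle is an isolated periodic orbit. We allow $H(n)=\infty$.

Our systems are built from flows on an interval $[0,r]$. Let $V$ be a real polynomial with $V(0)=V(r)=0$. The solutions of $\dot y=V(y)$ in $[0,r]$ exist for all times, and we write $e^{V}$ for the time-one map. It is an increasing diffeomorphism of $[0,r]$ with inverse $e^{-V}$.

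\begin{definition}
A {\bf word} of length $L$ and degree $m\geq1$ is a map
\[
F=e^{V_L}\circ\dots\circ e^{V_1},
\]
where the $V_i$ are polynomials of degree at most $m$ vanishing at $0$ and $r$. A {\bf crossing} of $F$ is an interval $[a,b]\subset(0,r)$ such that $(F(a)-a)(F(b)-b)<0$. It is {\bf attracting} if $F(a)>a$.
\end{definition}

The following proposition shows that the length and the degree of a word contribute additively to the degree of a planar system.

\begin{proposition}\label{prop:plane}
Suppose that a word of length $L$ and degree $m$ has $Z$ crossings with disjoint interiors, $Z_+$ of which are attracting. Then there is a planar polynomial system of degree at most $2L+2m-1$, whose only singular point is the origin, with at least $Z$ limit cycles. At least $Z_+$ of them are asymptotically stable.
\end{proposition}

\begin{proof}
Let $y=x_1^2+x_2^2$ and let $\theta$ be the polar angle. Put $\theta_i=\pi(i-\frac12)/L$ for $1\leq i\leq L$. For $\kappa>0$ define the positive definite quadratic forms
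\[
Q_i=(x_2\cos\theta_i-x_1\sin\theta_i)^2+\kappa^2(x_1\cos\theta_i+x_2\sin\theta_i)^2
\]
and the polynomials
\[
Q=\prod_{i=1}^LQ_i,\qquad N=\frac{\kappa}{2\pi}\sum_{i=1}^LV_i(x_1^2+x_2^2)\prod_{j\neq i}Q_j .
\]
The system
\begin{equation}\label{eq:plane}
\dot x_1=-x_2Q+x_1N,\qquad \dot x_2=x_1Q+x_2N
\end{equation}
has degree at most $2L+2m-1$. Away from the origin we have $\dot\theta=Q>0$ and $\dot y=2yN$. Hence there is no other singular point, and the orbits satisfy
\begin{equation}\label{eq:scalar}
\frac{dy}{d\theta}=\sum_{i=1}^L\rho_\kappa(\theta-\theta_i)V_i(y),
\qquad
\rho_\kappa(\theta)=\frac{\kappa}{\pi(\sin^2\theta+\kappa^2\cos^2\theta)} .
\end{equation}
The function $\rho_\kappa$ is positive and $\pi$-periodic, and its integral over a period is $1$. The interval $[0,r]$ is invariant under \eqref{eq:scalar}. Let $F_\kappa$ be the map $y(0)\mapsto y(\pi)$ on this interval.

We claim that $F_\kappa\to F$ uniformly as $\kappa\to0$. Fix $i$ and let $J_i=[\pi(i-1)/L,\pi i/L]$. For $\theta\in J_i$ and $j\neq i$, the distance from $\theta-\theta_j$ to $\pi\ZZ$ is at least $\pi/(2L)$. The terms with $j\neq i$ in \eqref{eq:scalar} are therefore $O(\kappa)$, uniformly on $J_i\times[0,r]$. For the same reason,
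\[
\mu_\kappa=\int_{J_i}\rho_\kappa(\theta-\theta_i)\,d\theta=1-O(\kappa).
\]
If only the $i$-th term is kept, the transition map across $J_i$ is exactly $e^{\mu_\kappa V_i}$. By Gronwall's inequality, the other terms change this map by at most $O(\kappa)\exp(\max_{[0,r]}|V_i'|)$. So the transition map across $J_i$ tends uniformly to $e^{V_i}$, and the claim follows by composition.

Fix $\kappa$ so small that the given crossings are crossings of $F_\kappa$ of the same type. The function $F_\kappa(y)-y$ is analytic on $(0,r)$ and not identically zero, so its zeros are isolated. In the interior of each crossing it has a zero at which it changes sign, and in an attracting crossing it has one where the sign changes from positive to negative.

The return map of \eqref{eq:plane} to the positive $x_1$-axis is $F_\kappa\circ F_\kappa$. Since $F_\kappa$ is increasing, the two maps have the same fixed points. Each of the zeros above therefore gives a limit cycle, which is asymptotically stable if the sign changes from positive to negative. A periodic orbit meets the positive $x_1$-axis only once, so these cycles are distinct.
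\end{proof}

\section{Approximate Conservation Laws}\label{sec:acl}

\subsection{A Small Example and the Notion of a Pool}

\begin{example}\label{ex:two}
Consider two species and two reactions with rates $R_1$ and $\delta R_2$, where $\delta$ is small:
\[
\dot q_1=R_1+\delta R_2,\qquad \dot q_2=-R_1+\delta R_2 .
\]
Each species follows $\pm R_1$ to leading order. The sum $q_1+q_2$ is conserved by the system truncated at $\delta=0$, and its derivative is $2\delta R_2$.

Suppose that $R_1$ and $R_2$ are polynomials of degree $d$ in a variable $y$, and that each $R_s$ has $d$ simple zeros in an interval $I_s$, with $I_1\cap I_2=\emptyset$. For small $\delta$, each of $\dot q_1$ and $\dot q_2$ changes sign $d$ times in $I_1$, and $\dot q_1+\dot q_2$ changes sign $d$ times in $I_2$. Two polynomials of degree $d$ thus provide $3d$ sign changes, and each of them is used only once in each interval.
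\end{example}

In general, a {\bf network} with $\ell$ species and $r$ reactions will mean a real $\ell\times r$ stoichiometric matrix $(S_{js})$ together with integer orders $\nu_1,\dots,\nu_r\geq0$. It defines the equations
\begin{equation}\label{eq:network}
\dot q_j=P_j=\sum_{s=1}^rS_{js}\,\delta^{\nu_s}R_s,\qquad 1\leq j\leq\ell .
\end{equation}
Only the right hand sides will be used, and the rates $R_s$ may have either sign. For a set $A$ of species we write
\[
\sigma_s(A)=\sum_{j\in A}S_{js}.
\]

\begin{definition}\label{def:pool}
A set $A$ of species is a {\bf pool of the reaction $s$} if $\sigma_s(A)\neq0$ and
\[
\sigma_{s'}(A)=0\quad\text{for all } s'\neq s \text{ with } \nu_{s'}\leq\nu_s .
\]
\end{definition}

If $A$ is a pool of $s$, then $\sum_{j\in A}q_j$ is conserved by all the reactions faster than $s$. It is thus a linear approximate conservation law, in the spirit of \cite{DIL}. We are interested in networks with the following property.

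\begin{condition}\label{cond:pools}
For every reaction $s$, a partition $\cP_s$ of the species into pools of $s$ is given.
\end{condition}

We call $T=\sum_s|\cP_s|$ the {\bf number of pools}. In Example~\ref{ex:two} we have $\cP_1=\{\{1\},\{2\}\}$, $\cP_2=\{\{1,2\}\}$ and $T=3$.

\subsection{Pools as Slow Variables}

The next lemma is analogous to the principle of \cite{DIL}.

\begin{lemma}\label{lem:slow}
If $A$ is a pool of $s$, then for fixed values of $R_1,\dots,R_r$,
\[
\sum_{j\in A}P_j=\delta^{\nu_s}\big(\sigma_s(A)R_s+O(\delta)\big)\qquad\text{as }\delta\to0 .
\]
\end{lemma}

\begin{proof}
The sum equals $\sum_{s'}\sigma_{s'}(A)\delta^{\nu_{s'}}R_{s'}$. By Definition~\ref{def:pool}, every non-zero term with $s'\neq s$ has $\nu_{s'}\geq\nu_s+1$.
\end{proof}

\begin{remark}\label{rem:rank}
Under Condition~\ref{cond:pools}, choose $A_s\in\cP_s$ for each $s$ and list the reactions by increasing order. The matrix $(\sigma_{s'}(A_s))_{s,s'}$ is then triangular with non-zero diagonal, so $(S_{js})$ has rank $r$. It follows that $r\leq\ell$ and $T\leq r\ell\leq\ell^2$.
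\end{remark}

\subsection{Networks with Many Pools}

We now show that the exponent $2$ in Remark~\ref{rem:rank} can be approached.

\begin{theorem}\label{th:pools}
Let $k,w\geq1$ be integers and let $p=k2^w+1$. There is a network satisfying Condition~\ref{cond:pools} with
\[
\ell=p^{k+1},\qquad r=2^{wk},\qquad T\geq r\,\ell\,p^{-w}.
\]
\end{theorem}

The reactions will be indexed by $X=\{0,1,\dots,2^w-1\}^k$. For $x\in X$ we write the binary expansion of all the coordinates at once,
\[
x=\sum_{h=0}^{w-1}2^h x^{(h)},\qquad x^{(h)}\in\{0,1\}^k .
\]
The proof relies on one observation about these digit vectors. Here $|\cdot|$ is the Euclidean norm.

\begin{lemma}\label{lem:digits}
Let $x,z\in X$ be distinct. If $\langle x^{(h)},z-x\rangle\equiv0 \pmod p$ for all $0\leq h<w$, then $|z|^2>|x|^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:digits}]
We have $|\langle x^{(h)},z-x\rangle|\leq k(2^w-1)<p$, so the congruences are equalities of integers. Multiplying them by $2^h$ and summing gives $\langle x,z-x\rangle=0$. Hence $|z|^2=|x|^2+|z-x|^2>|x|^2$.
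\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pools}]
The species are the elements $g=(g_0,g')$ of the group $G=(\ZZ/p\ZZ)\times(\ZZ/p\ZZ)^k$. To a reaction $z\in X$ we attach the character
\[
\chi_z(g)=\exp\!\Big(\frac{2\pi\mathrm{i}}{p}\big(g_0+\langle z,g'\rangle\big)\Big),
\]
and we set
\[
S_{gz}=\operatorname{Re}\chi_z(g),\qquad \nu_z=|z|^2 .
\]
Since $p$ is odd, no $p$-th root of unity is purely imaginary. So all the $S_{gz}$ are non-zero.

For $x\in X$, let $\Gamma_x$ be the subgroup of $G$ generated by the $w$ elements
\[
\gamma_{x,h}=\big(-\langle x^{(h)},x\rangle,\;x^{(h)}\big),\qquad 0\leq h<w,
\]
and let $\cP_x$ be the partition of $G$ into cosets of $\Gamma_x$. As $|\Gamma_x|\leq p^w$, we have $|\cP_x|\geq\ell p^{-w}$.

It remains to check that a coset $A=g+\Gamma_x$ is a pool of $x$. By orthogonality of characters,
\[
\sigma_z(A)=
\begin{cases}
|\Gamma_x|\,S_{gz}&\text{if $\chi_z$ is trivial on $\Gamma_x$},\\
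0&\text{otherwise}.
\end{cases}
\]
On the generators we find
\[
\chi_z(\gamma_{x,h})=\exp\big(2\pi\mathrm{i}\,\langle x^{(h)},z-x\rangle/p\big).
\]
Thus $\chi_x$ is trivial on $\Gamma_x$, and $\sigma_x(A)\neq0$. If $z\neq x$ and $\nu_z\leq\nu_x$, then Lemma~\ref{lem:digits} shows that $\chi_z$ is not trivial on $\Gamma_x$, and $\sigma_z(A)=0$.
\end{proof}

\section{Limit Cycles from Approximate Conservation Laws}\label{sec:cycles}

The link between the two previous sections is the following result.

\begin{theorem}\label{th:transfer}
Consider a network satisfying Condition~\ref{cond:pools}, with $\ell$ species, $r$ reactions and $T$ pools. For every integer $d\geq1$ there is a planar polynomial system of degree at most
\[
14\ell+6r+2d+5
\]
that has a unique singular point and at least $dT$ limit cycles. At least $\lfloor d/2\rfloor T$ of them are asymptotically stable.
\end{theorem}

To prove it, we give each reaction its own interval, and each species a small flow with velocity proportional to $P_j$. On the interval of the reaction $s$, we shift these flows so that the members of a pool of $s$ act at the same place and different pools act far apart. The shifts must differ from one interval to the next, and we first show that this costs little.

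\subsection{Independent Shifts on Adjacent Intervals}

Let
\[
\omega(y)=\prod_{s=0}^r(y-s),\qquad v=\omega^2,\qquad I_s=(s-1,s)\quad\text{for }1\leq s\leq r .
\]
Let $Y_s$ be the solution of $Y'=v(Y)$ with $Y_s(0)=s-\frac12$. It is an increasing diffeomorphism from $\RR$ onto $I_s$, with limits $s-1$ at $-\infty$ and $s$ at $+\infty$. We use $\tau=Y_s^{-1}(y)$ as a coordinate on $I_s$. For any polynomial $u$, the equation $\dot y=u(y)v(y)$ preserves $I_s$ and reads there
\begin{equation}\label{eq:tau}
\dot\tau=u(Y_s(\tau)).
\end{equation}
The right hand side is bounded and has a bounded derivative. Taking $u$ constant, we see that $e^{Kv}$ is the translation $\tau\mapsto\tau+K$ on every $I_s$.

\begin{lemma}\label{lem:shift}
Let $b_1,\dots,b_r\in\RR$, and let $u$ be the polynomial of degree less than $r$ with $u(s)=b_s$ for $1\leq s\leq r$. Define
\[
W_K=e^{-Kv}\circ e^{uv}\circ e^{Kv}.
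\]
Then $W_K$ and $W_K^{-1}$ are words of length $3$ and degree $3r+1$. As $K\to+\infty$, they converge on $I_s$ to $\tau\mapsto\tau+b_s$ and $\tau\mapsto\tau-b_s$ respectively, locally uniformly in $\tau$.
\end{lemma}

\begin{proof}
We have $W_K^{-1}=e^{-Kv}\circ e^{-uv}\circ e^{Kv}$ and $\deg v=2r+2$, which gives the first statement. By \eqref{eq:tau}, the maps $W_K^{\pm1}$ are the time $\pm1$ maps of
\[
\dot\tau=u(Y_s(\tau+K)).
\]
The right hand side is bounded independently of $K$, so orbits starting in a given compact set stay in a fixed compact set for times in $[-1,1]$. On that set the right hand side tends uniformly to $u(s)=b_s$.
\end{proof}

\subsection{The Scaling Procedure}

We choose parameters $\delta,\Lambda,\varepsilon,K$ in this order, and Proposition~\ref{prop:plane} then chooses $\kappa$. Each choice has to preserve finitely many strict inequalities, and none of them affects the degree bound.

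\begin{proof}[Proof of Theorem~\ref{th:transfer}]
{\bf 1. The rates and the choice of $\delta$.}
In each $I_s$ fix points $y_{s,0}<\dots<y_{s,d}$, and put
\[
R_s(y)=\omega(y)\prod_{i=1}^d\Big(y-\frac{y_{s,i-1}+y_{s,i}}{2}\Big).
\]
The numbers $R_s(y_{s,i})$, $0\leq i\leq d$, are non-zero and alternate in sign. With these rates, \eqref{eq:network} defines polynomials $P_1,\dots,P_\ell$ of degree at most $r+1+d$, all vanishing at $0,1,\dots,r$. By Lemma~\ref{lem:slow} we can fix $\delta>0$ such that, for every $s$ and every $A\in\cP_s$, the numbers
\begin{equation}\label{eq:alt}
\sum_{j\in A}P_j(y_{s,i}),\qquad 0\leq i\leq d,
\end{equation}
are non-zero and alternate in sign.

\medskip\noindent
{\bf 2. Separation of the pools and the choice of $\Lambda$.}
Number the pools in $\cP_s$ from $1$ to $|\cP_s|$, and let $a_s(j)$ be the number of the pool containing $j$. Define
\[
M_s(\tau)=\sum_{j=1}^\ell P_j\big(Y_s(\tau-\Lambda a_s(j))\big)
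\]
and the test points
\[
\tau_{s,a,i}=Y_s^{-1}(y_{s,i})+\Lambda a,\qquad 1\leq a\leq|\cP_s|,\quad 0\leq i\leq d .
\]
Consider $M_s(\tau_{s,a,i})$. A term with $a_s(j)=a$ equals $P_j(y_{s,i})$. A term with $a_s(j)\neq a$ tends to $P_j(s-1)=0$ or to $P_j(s)=0$ as $\Lambda\to\infty$. Hence $M_s(\tau_{s,a,i})$ tends to the number \eqref{eq:alt} of the $a$-th pool.

We fix $\Lambda$ so large that, for all $s$ and $a$, the numbers $M_s(\tau_{s,a,i})$ are non-zero and alternate in sign with $i$. We also require that, for each $s$, the intervals $[\tau_{s,a,0},\tau_{s,a,d}]$ be pairwise disjoint.

\medskip\noindent
{\bf 3. The slow drift and the choice of $\varepsilon$.}
Let $W_j$ be the map of $I_1\cup\dots\cup I_r$ that acts on $I_s$ as $\tau\mapsto\tau-\Lambda a_s(j)$. Put
\begin{equation}\label{eq:ideal}
E_j=W_j^{-1}\circ e^{\varepsilon P_jv}\circ W_j,\qquad E=E_\ell\circ\dots\circ E_1 .
\end{equation}
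By \eqref{eq:tau}, the restriction of $E_j$ to $I_s$ is the time-$\varepsilon$ map of
\[
\dot\tau=P_j\big(Y_s(\tau-\Lambda a_s(j))\big).
\]
These right hand sides are bounded and have bounded derivatives. Therefore, on $I_s$,
\[
E(\tau)=\tau+\varepsilon M_s(\tau)+O(\varepsilon^2).
\]
We fix $\varepsilon>0$ so small that $E(\tau)-\tau$ has the sign of $M_s(\tau)$ at every test point.

\medskip\noindent
{\bf 4. Polynomial shifts and the choice of $K$.}
For each $j$, apply Lemma~\ref{lem:shift} with $b_s=-\Lambda a_s(j)$ to obtain a word $W_{j,K}$. Replace $W_j$ by $W_{j,K}$ in \eqref{eq:ideal}, and call the resulting composition $F$. It is a word of length $L=7\ell$ and degree $m=3r+3+d$, since $\deg(P_jv)\leq m$.

Locally uniform convergence of continuous maps $\RR\to\RR$ is preserved by composition. So $F\to E$ on every $I_s$ as $K\to\infty$. We fix $K$ such that $F(\tau)-\tau$ has the sign of $M_s(\tau)$ at every test point.

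\medskip\noindent
{\bf 5. Counting.}
As $Y_s$ is increasing, the displacement of $F$ has the same sign in the coordinates $\tau$ and $y$. The intervals
\[
[Y_s(\tau_{s,a,i-1}),\,Y_s(\tau_{s,a,i})],\qquad 1\leq s\leq r,\quad 1\leq a\leq|\cP_s|,\quad 1\leq i\leq d,
\]
are therefore $dT$ crossings of $F$ with disjoint interiors. For fixed $s$ and $a$, every second one is attracting. Proposition~\ref{prop:plane} now gives the required system, of degree at most $2L+2m-1=14\ell+6r+2d+5$.
\end{proof}

\subsection{The Lower Bound for Hilbert Numbers}

We can now prove \eqref{eq:main}, in a slightly stronger form.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. For all sufficiently large $n$, there is a planar polynomial system of degree at most $n-2$ that has a unique singular point and at least
\begin{equation}\label{eq:count}
n^3\exp\!\big(-C(\log n\,\log\log n)^{2/3}\big)
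\end{equation}
asymptotically stable limit cycles. In particular,
\[
\liminf_{n\to\infty}\frac{\log H(n)}{\log n}\geq3 .
\]
\end{theorem}

\begin{proof}
Put $\lambda=\log n$ and $w=\lceil(\lambda\log\lambda)^{1/3}\rceil$. Let $k$ be the largest positive integer such that
\[
(k2^w+1)^{k+1}\leq n/40 .
\]
It exists for large $n$, because $w=o(\lambda)$. Take the network of Theorem~\ref{th:pools}, with $p=k2^w+1$ and $\ell=p^{k+1}$, and apply Theorem~\ref{th:transfer} with $d=\lfloor n/5\rfloor$. Since $r\leq\ell\leq n/40$, the degree is at most $n/2+2n/5+5$, which is at most $n-2$ for $n\geq70$.

We next bound $\ell$ from below. We have $(k+1)2^w+1\leq(1+1/k)p\leq2p$ and $(1+1/k)^{k+1}\leq4$. The maximality of $k$ then gives
\[
\frac n{40}<\big((k+1)2^w+1\big)^{k+2}\leq8p\ell ,
\]
that is, $\ell>n/(320p)$. Using also $p\leq2k\,2^w$, we obtain
\[
T\;\geq\;\ell^2\,\frac{2^{wk}}{p^{k+1+w}}
\;\geq\;\frac{n^2}{320^2}\,\frac{2^{wk}}{p^{k+w+3}}
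\;\geq\;\frac{n^2}{320^2}\,(2k)^{-(k+w+3)}\,2^{-w(w+3)} .
\]
From $2^{wk}\leq n$ we get $k\leq\lambda/(w\log2)$. Consequently
\[
(k+w+3)\log(2k)+w(w+3)\log2
=O\Big(\frac{\lambda\log\lambda}{w}+w\log\lambda+w^2\Big)
=O\big((\lambda\log\lambda)^{2/3}\big).
\]
The number of stable limit cycles is at least $\lfloor d/2\rfloor T$, and $\lfloor d/2\rfloor\geq n/11$ for large $n$. This proves \eqref{eq:count}.
\end{proof}

The same question has been asked for chemical systems, see for instance \cite{EK}. A standard change of time transfers the bound to them.

\begin{corollary}
For all sufficiently large $n$, there is a mass action network with two species and reactions of order at most $n$ whose number of asymptotically stable positive limit cycles is at least \eqref{eq:count}.
\end{corollary}

\begin{proof}
Translate the system of Theorem~\ref{th:main} so that the cycles counted there lie in the open positive quadrant, and multiply both right hand sides by $x_1x_2$. The degree is then at most $n$, and the oriented orbits in the quadrant are unchanged. Every term $c\,x_1^{\alpha_1}x_2^{\alpha_2}$ in the equation for $x_i$ has $\alpha_i\geq1$. It is the mass action term of the reaction with rate constant $|c|$ that has reactant $\alpha_1A_1+\alpha_2A_2$ and changes the number of molecules of $A_i$ by the sign of $c$.
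\end{proof}

\section{Conclusions}

We have shown that Hilbert numbers grow at least like $n^{3-o(1)}$. Each of the three factors of $n$ has its own origin. There are $n^{1-o(1)}$ reactions, each reaction has $n^{1-o(1)}$ disjoint pools, and each pool gives a number of cycles proportional to $n$. Only the number of species, the number of reactions and the degree of the rates enter the degree of the system. The number of pools does not.

The exponent $3$ is the limit of Theorem~\ref{th:transfer}, because $dT\leq d\ell^2$ by Remark~\ref{rem:rank}. The construction therefore neither confirms nor contradicts the upper bounds proposed by Lloyd and Smale. We also do not know whether the factor $n^{-o(1)}$ can be removed.

The result is asymptotic. The parameters are chosen on successively separated scales, and we obtain no new records in low degree. Our systems are not constructed as perturbations of polynomial Hamiltonian systems, so we make no claim about zeros of Abelian integrals. It would be interesting to know whether pools can be used in that problem too.

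\section{A Case Study: A Binary Network}\label{sec:case}

\subsection{The Network and its Pools}

Taking $k$-fold products of Example~\ref{ex:two} gives a superquadratic bound with explicit constants, without using Theorem~\ref{th:pools}. Let both the species $J$ and the reactions $U$ be the subsets of $\{1,\dots,k\}$, and put
\[
S_{JU}=(-1)^{|J\setminus U|},\qquad \nu_U=|U| .
\]
Up to the order of its columns, this is the Walsh--Hadamard matrix. Let $\cP_U$ be the partition of the species according to the value of $J\setminus U$. For the class $A$ on which $J\setminus U=J_0$, we find
\[
\sigma_{U'}(A)=(-1)^{|J_0\setminus U'|}\sum_{J_1\subseteq U}(-1)^{|J_1\setminus U'|}
=\begin{cases}\pm2^{|U|}&\text{if }U\subseteq U',\\ 0&\text{otherwise}.\end{cases}
\]
If $U'\neq U$ and $|U'|\leq|U|$, then $U\not\subseteq U'$. So $A$ is a pool of $U$, and Condition~\ref{cond:pools} holds with
\[
\ell=r=2^k,\qquad T=\sum_{U}2^{k-|U|}=3^k .
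\]

\subsection{The Resulting Bound}

Theorem~\ref{th:transfer} with $d=6\cdot2^k$ gives
\[
H\big(2^{k+5}+5\big)\geq6^{k+1}\qquad\text{for all }k\geq1 .
\]
This simple network already yields the exponent $\log_26>2.58$.

\end{document}
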